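\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dep}{\operatorname{dp}}
\newcommand{\ncl}{\operatorname{ncl}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\nor}{\vartriangleleft}
\begin{document}

\title{Laws and lengths of finite groups; residually finite groups with
commutators of bounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $p$ be a prime and $G$ a finite $p$-soluble group with Sylow $p$-subgroup
$P$. The \emph{$p$-length} $\ell_p(G)$ is the least number of $p$-factors in a
normal series of $G$ whose factors are $p$-groups and $p'$-groups. Two
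classical theorems bound it in terms of $P$:

\begin{description}
\item[(A)] if $P$ has exponent $p^e$ then $\ell_p(G)\leq 2e$;
\item[(B)] if $P$ has derived length $s$ then $\ell_p(G)\leq s$.
\end{description}

\noindent They are due to Hall and Higman \cite{HH} for odd $p$, and to
Bryukhanova \cite{B1,B2} for $p=2$. Statement (A) underlies the reduction of
the Restricted Burnside Problem to $p$-groups.

In each case $P$ is assumed to satisfy a \emph{law}, and the proof depends on
the shape of that law. J.~S.~Wilson asked whether any law will do: \emph{given
a proper variety of groups, is there a bound for the $p$-lengths of the finite
$p$-soluble groups whose Sylow $p$-subgroups belong to it?} This is Problem
9.68 in the Kourovka Notebook \cite{KN}. The earlier positive answers known to
us concern varieties contained in products of soluble varieties and varieties
of finite exponent; see the survey \cite{Kh}. For arbitrary laws, the closest
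result is that of Fumagalli, Leinen and Puglisi \cite{FLP}, who bound the
\emph{nonsoluble} length of a finite group by the length of its shortest law.

The purpose of this paper is to answer Wilson's question affirmatively, with a
bound that is linear in the length of the law and independent of $p$. A second
argument handles groups whose order involves many primes. Together they give
the following results:

\begin{itemize}
\item \emph{The finite soluble groups satisfying a given law have bounded
Fitting height.}
\item \emph{If a residually finite group satisfies $[x,y]^n=1$, then its
derived group is locally finite.}
\end{itemize}

\noindent The second answers a question of Shumyatsky (\cite{KN}, Problem
17.126). Our method resembles the analysis of chief factors by Nikolov
and Segal \cite{NS}, in a way explained in Subsection \ref{overview}.

\subsection{Results on finite groups}

Throughout, $w$ is a non-trivial element, of length $|w|$, in the free group
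$F$ on $x_1,\ldots,x_d$.

\subsubsection{The $p$-length}

Let $I$ be the augmentation ideal of $\F_p[F]$, and let $m_p(w)$ be the
largest $m$ with $w-1\in I^m$. Then $m_p(w)\leq|w|$ (see Subsection
\ref{deriv}). Put
\[
\kappa_2=13,\qquad \kappa_3=3,\qquad \kappa_p=2\quad(p\geq5).
\]

\begin{theorem}\label{A}
Let $G$ be a finite $p$-soluble group whose Sylow $p$-subgroups satisfy the
law $w=1$. Then
\[
\ell_p(G)\leq\kappa_p\,(m_p(w)-1)<13\,|w|.
\]
\end{theorem}

This is the case $N=G$ of a relative version, proved in Section \ref{plength}:

\begin{theorem}\label{B}
Let $G$ be a finite $p$-soluble group, $P$ a Sylow $p$-subgroup and $N$ a
normal subgroup. If $w$ is constant on
$g_1(P\cap N)\times\cdots\times g_d(P\cap N)$ for some $g_1,\ldots,g_d\in P$,
then $\ell_p(N)\leq\kappa_p\,(m_p(w)-1)$.
\end{theorem}

\subsubsection{The Fitting height}

A soluble group can have abelian Sylow subgroups and arbitrarily large Fitting
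height $\h(G)$. To bound $\h(G)$ one must therefore impose the law on the
whole group. In Section \ref{fitting} we prove

\begin{theorem}\label{C}
There is a function $f$ such that every finite group satisfying the law $w=1$
has a normal series of length at most $f(|w|)$ in which each factor is
nilpotent or a direct product of non-abelian simple groups.
\end{theorem}

\noindent Our $f$ grows very fast. However, if $G$ is soluble and every prime
divisor of $|G|$ is large in terms of $|w|$, we obtain $\h(G)<|w|$.

\subsection{Results on infinite groups}

\subsubsection{Profinite groups}

\begin{corollary}\label{prof}
A profinite group that satisfies a law has a finite series of closed normal
subgroups in which each factor is pronilpotent or a Cartesian product of
non-abelian finite simple groups.
\end{corollary}

\noindent Wilson \cite{W} obtained such a series for profinite torsion groups.
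Theorem \ref{B} gives information in the opposite situation.

\begin{corollary}\label{free}
Let $G$ be a profinite group whose finite continuous quotients are $p$-soluble
of unbounded $p$-length, and let $P$ be a Sylow pro-$p$ subgroup. For each
$d$, the $d$-tuples that freely generate an abstract free group form a
comeagre subset of $P^d$.
\end{corollary}

\subsubsection{Residually finite groups}

The next result reduces questions of Burnside type, for groups with a law, to
residually-$p$ groups.

\begin{corollary}\label{prop}
An infinite finitely generated residually finite group that satisfies a law
has a subgroup of finite index whose pro-$p$ completion is infinite for some
prime $p$.
\end{corollary}

A \emph{multilinear commutator} is a word formed by nesting commutators of
distinct variables, such as $[[x_1,x_2],[x_3,x_4,x_5]]$.

\begin{theorem}\label{D}
Let $v$ be a multilinear commutator and $n$ a positive integer. If a
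residually finite group $G$ satisfies the law $v^n=1$, then the verbal
subgroup $v(G)$ is locally finite.
\end{theorem}

For $v=x_1$ this is Zelmanov's solution of the Restricted Burnside Problem.
Shumyatsky proved it when $n$ is a prime power \cite{S1,S2}, using Zelmanov's
Lie-theoretic work, and our proof relies on that case. For general $n$ and
$v=[x_1,x_2]$, he proved it assuming that every product of $68$ commutators
has order dividing $n$ \cite{S3}. The same question for arbitrary words $v$ is
Problem 15.104 of \cite{KN}; we do not settle it in that generality.

\begin{corollary}\label{exp}
If a finite $d$-generator group $G$ satisfies $[x,y]^n=1$, then the exponent
of $G'$ is bounded in terms of $d$ and $n$.
\end{corollary}

\subsection{Plan of the proofs, conventions}\label{overview}

In \S2.1 of \cite{NS}, Nikolov and Segal show that suitable elements of a
finite group act far from trivially on its non-central chief factors. Their
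induction alternates between two kinds of action. A linear action is
controlled by the permutation action on a system of imprimitivity, and a
permutation action is controlled by the action on a chief factor higher up.
Primitive modules are treated separately, through the (generalized) Fitting
subgroup.

Our induction alternates similarly, with a different quantity. Instead of the fixed space of
an element, we consider those $a\in\F_p[F]$ that annihilate a module whenever
the variables are evaluated in $P$, and we ask how deep $a$ must lie in the
filtration by powers of $I$. In Section \ref{modules} we pass from a module to
a permutation module annihilated by the same $a$, at a bounded cost in
$p$-length. In Section \ref{perm} we pass from a permutation module to a chief
factor annihilated by the \emph{derivatives} of $a$. Differentiation lowers
the depth, so the two steps can be repeated only a bounded number of times.

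Section \ref{fitting} uses a device resembling one in \cite{NS} (\S\S2.3, 3.3):
multiply the entries of a word by elements of a minimally chosen normal
subgroup, and show by counting that most choices are good. Shortening a word
by one letter at each step is in the spirit of Ab\'ert's argument for
separating actions \cite{Ab}. The reduction to normal subgroups of class two
goes back to \cite{HH}.

Theorems \ref{A} and \ref{B}, and the soluble case of Theorem \ref{C}, do not
depend on the classification of finite simple groups.

\subsubsection{Derivatives}\label{deriv}

We use the right-handed form of Fox's derivatives \cite{Fo}. These are the
linear maps $D_j$ on $\Z[F]$, or on $\F_p[F]$, with
\[
D_j(x_i)=\delta_{ij},\qquad D_j(uu')=D_j(u)u'+D_j(u')\qquad(u,u'\in F).
\]
For $a\in I$ we have $a=\sum_j(x_j-1)D_j(a)$. Therefore
\begin{equation}\label{drop}
a\in I\smallsetminus I^{m+1}\ \Longrightarrow\ D_j(a)\notin I^m
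\text{ for some }j.
\end{equation}

Let $R$ be a normal subgroup of prime-power order in a group $G$, and fix
$\mathbf g\in G^d$. For $\mathbf b\in R^d$ write
$\mathbf{gb}=(g_1b_1,\ldots,g_db_d)$, and define $\beta_u(\mathbf b)\in R$ by
$u(\mathbf{gb})=u(\mathbf g)\beta_u(\mathbf b)$. Then
$\beta_{uu'}=\beta_u^{u'(\mathbf g)}\beta_{u'}$, so in the $G$-module
$R/\Phi(R)$ we have
\begin{equation}\label{fox}
\beta_u(\mathbf b)=\sum_j b_j\cdot D_j(u)(\mathbf g).
\end{equation}

To see that $m_p(w)\leq|w|$, write $w=x_{i_1}^{e_1}\cdots x_{i_s}^{e_s}$ with
non-zero exponents and adjacent indices distinct, and let $n_t$ be the
$p$-part of $|e_t|$. Substitute $1+X_j$ for $x_j$ in the ring of non-commuting
power series over $\F_p$. The monomial $X_{i_1}^{n_1}\cdots X_{i_s}^{n_s}$ has
degree at most $|w|$, and its coefficient is $\prod_t(e_t/n_t)\neq0$.

\subsubsection{Notation}

In Sections \ref{perm}--\ref{fitting}, all groups other than $F$ are finite,
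and modules are finite-dimensional right modules. If $G$ acts on a set, module
or group $X$, then $G^X$ is the group induced on $X$. A \emph{$p$-chief
factor} is a chief factor that is a $p$-group. We write $\ell$ for $\ell_p$.
For a subgroup $K$ of a $p$-soluble group $G$, the normal closure is
$\ncl_G(K)$, and the \emph{depth} of $K$ is
\[
\dep(K,G)=\ell(\ncl_G(K)).
\]

\subsubsection{Facts about finite groups}

The following are standard for $p$-soluble groups (\cite{Hu}, Chapter VI).

\begin{description}
\item[(L1)] $\ell$ does not increase on passing to subgroups or quotients, and
it is subadditive in extensions. The $p$-length of a product of normal
subgroups is the maximum of their $p$-lengths.

\item[(L2)] If $N\nor G$ and $\ell(N)>0$, then $\ell(N^A)\geq\ell(N)-1$ for
some $p$-chief factor $A$ of $G$ inside $N$. (The common centralizer in $N$ of
these factors has a normal $p$-complement.)

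\item[(L3)] If $O_p(G)=1$ then $O_{p'}(G)$ contains its centralizer.
\end{description}

\begin{proposition}\label{thompson}
\emph{(\cite{Go}, 5.3.11)} A finite $q$-group has a characteristic subgroup
$Q$, with $Q/\mathrm Z(Q)$ elementary abelian, on which every non-trivial
$q'$-automorphism acts non-trivially.
\end{proposition}

\begin{proposition}\label{roquette}
\emph{(\cite{Go}, 5.4.10)} A finite $p$-group whose abelian normal subgroups
are all cyclic is cyclic if $p$ is odd, and has a cyclic subgroup of index at
most $2$ if $p=2$.
\end{proposition}

\begin{proposition}\label{mcl}
\emph{\cite{M}} Let $n\geq2$. An irreducible subgroup of $\mathrm{GL}_n(2)$
generated by transvections is $\mathrm{SL}_n(2)$, or else $n\geq4$ is even and
it is one of $\mathrm{Sp}_n(2)$, $\mathrm O_n^{\pm}(2)$, $\mathrm{Sym}(n+1)$,
$\mathrm{Sym}(n+2)$.
\end{proposition}

\noindent The only $2$-soluble groups in this list are $\mathrm{SL}_2(2)$ and
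$\mathrm O_4^+(2)$, and both have $2$-length $1$.

\section{Permutation actions}\label{perm}

Let $P$ be a Sylow $p$-subgroup of $G$, let $N\nor G$, and let $\mathbf C$ be
a coset of $(P\cap N)^d$ in $P^d$.

\medskip\noindent\textbf{Definition.} An element $a\in\F_p[F]$ is a
\emph{$\mathbf C$-identity} of a $P$-module $V$ of characteristic $p$ if
$Va(\mathbf g)=0$ for every $\mathbf g\in\mathbf C$.

\medskip Such identities pass to sections and direct sums, and are unaffected
by extension of scalars. In a quotient $\overline G$ of $G$, the image of
$\mathbf C$ is a coset of $(\overline P\cap\overline N)^d$; we denote it again
by $\mathbf C$.

\begin{proposition}\label{up}
Let $\Omega$ be a faithful $G$-set and $A$ a $p$-chief factor of $G$ inside
$N$. If $a$ is a $\mathbf C$-identity of $\F_p[\Omega]$, then each $D_j(a)$ is
a $\mathbf C$-identity of $A$.
\end{proposition}

For a $p$-subgroup $R$ and an $R$-orbit $O\subseteq\Omega$, put
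$R_O=R_\omega\Phi(R)$, where $R_\omega$ is the stabilizer of a point
$\omega\in O$. This subgroup is normal in $R$, so it does not depend on
$\omega$. Let $R^*=\bigcap_OR_O$.

\begin{lemma}\label{local}
With $\Omega$ and $A$ as above, there exist $L$ with $P\leq L\leq G$ and
$L^A=G^A$, and $R\nor L$ with $R\leq P\cap N$, such that $A$ is a composition
factor of the $L$-module $R/R^*$.
\end{lemma}

\begin{proof}
Say $A=M/M_0$ with $M\leq N$. Put $R_0=P\cap M$ and $L=\mathrm N_G(R_0)$. The
Frattini argument gives $G=LM$. Hence $L^A=G^A$, and $A$ is $L$-isomorphic to
a chief factor of $L$ inside $R_0$. Define $R_{i+1}=R_i^*$; these subgroups
are normal in $L$. If $R_i\neq1$ then some point stabilizer in $R_i$ is
proper, so $R_{i+1}<R_i$. By the Jordan--H\"older theorem, some $R_i$ will
serve as $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{up}]
Take $L$ and $R$ as in the lemma. Choose a point $\omega_O$ in each $R$-orbit
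$O$, and let $t=\sum_O\omega_O\in\F_p[\Omega]$. Fix an orbit $O$, and define a
linear map $\phi:\F_p[\Omega]\to R/R_O$ by sending $\omega_Or$ to
$\overline r=rR_O$, and points outside $O$ to zero. For $y\in P$, exactly one
of the points making up $ty$ lies in $O$. Hence
\[
\phi(tyr)=\phi(ty)+\overline r\qquad(y\in P,\ r\in R).
\]
Write $a=\sum_uc_uu$. Let $\mathbf g\in\mathbf C$ and $\mathbf b\in R^d$, so
that $\mathbf{gb}\in\mathbf C$. Then
\[
0=\phi(t\,a(\mathbf{gb}))-\phi(t\,a(\mathbf g))
=\sum_uc_u\overline{\beta_u(\mathbf b)}.
\]
This holds for every $O$, so by (\ref{fox}) the element
$\sum_jb_j\cdot D_j(a)(\mathbf g)$ is zero in $R/R^*$. As $\mathbf b$ is
arbitrary, each $D_j(a)(\mathbf g)$ annihilates $R/R^*$, and therefore $A$.
\end{proof}

The next lemma is needed only for the prime $2$.

\begin{lemma}\label{two}
Let $p=2$, let $G$ be $2$-soluble and faithful on $\Omega$, and suppose that
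$K\nor P$ has no orbit of length greater than $2$. Then $\dep(K,G)\leq2$.
\end{lemma}

\begin{proof}
By (L2), it suffices to show that $\dep(K^A,G^A)\leq1$ for each $2$-chief
factor $A$. Take $L$ and $R$ as in Lemma \ref{local}, with $N=G$, and let $O$
be an $R$-orbit. We have $[R,K]\leq K\cap R$, and the image of $K\cap R$ in
$R/R_O$ has order at most $2$.

Let $z\in K$. If $Oz=O$ then $z$ normalizes $R_O$. If $Oz\neq O$, then the
$K$-orbit of each $\omega\in O$ is $\{\omega,\omega z\}$, so $K\cap R$ fixes
$O$ pointwise; thus $[R,z]\leq R_O$, and again $z$ normalizes $R_O$. In either
case $z$ acts on $R/R_O$ trivially or as a transvection.

Since $L$ permutes the subgroups $R_O$, the same is true of all
$L$-conjugates of $z$. Put $M=\ncl_L(K)$. Then $A$ is a direct sum of
irreducible $M$-modules, each a composition factor of some $R/R_O$. On each of
them $M$ induces a group generated by transvections. So $\ell(M^A)\leq1$ by
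Proposition \ref{mcl}.
\end{proof}

\section{Modules}\label{modules}

In this section all groups are $p$-soluble, and $k$ is an algebraic closure of
$\F_p$. We are going to find large permutation modules among the sections of a
given module. They all arise from the following observation.

\begin{lemma}\label{blocks}
Let $P$ be a $p$-group and $V=\bigoplus_{\theta\in\Theta}V_\theta$ a
$kP$-module, where the $V_\theta$ are non-zero subspaces permuted by $P$. Then
$k[\Theta]$ embeds in $V$.
\end{lemma}

\begin{proof}
The stabilizer of $\theta$ fixes a non-zero vector in $V_\theta$. Choose one
such vector for each orbit, and take the span of their translates.
\end{proof}

\subsection{Normal subgroups of class two}

\begin{lemma}\label{frattini}
Suppose that $O_p(G)=1$. Let $P$ be a Sylow $p$-subgroup and let $K\leq P$.
Then there exist $L$ with $P\leq L\leq G$, a prime $q\neq p$, and a normal
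$q$-subgroup $Q$ of $L$, such that $Q/\mathrm Z(Q)$ is elementary abelian and
\[
\dep(K^Q,L^Q)\geq\dep(K,G).
\]
\end{lemma}

\begin{proof}
We may assume that $G\neq1$. Put $H=O_{p'}(G)$. For each prime $q$ dividing
$|H|$, choose a $P$-invariant Sylow $q$-subgroup $H_q$ of $H$, and let
$Q_q\leq H_q$ be given by Proposition \ref{thompson}. Set
\[
L_q=\mathrm N_G(H_q),\qquad C_q=\mathrm C_{L_q}(Q_q),\qquad M_q=HC_q.
\]
Since $G=HL_q$, the subgroup $M_q$ is normal in $G$, and $G/M_q$ is a quotient
of $L_q/C_q$. Comparing orders we see that $P\cap M_q=P\cap C_q$, and this
group centralizes $H_q$. So $P\cap\bigcap_qM_q$ centralizes $H$, and is
trivial by (L3). Thus $\bigcap_qM_q$ is a $p'$-group. It follows that for some
$q$ the image of $K$ in $G/M_q$ has depth $\dep(K,G)$. Take $L=L_q$ and
$Q=Q_q$.
\end{proof}

We shall work under the following hypothesis:

\begin{description}
\item[(*)] $P$ is a Sylow $p$-subgroup of $L$, and $Q$ is a normal
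$q$-subgroup of $L$ with $q\neq p$ and $Q/\mathrm Z(Q)$ elementary abelian;
$V$ is a $kL$-module on which $Q$ acts faithfully.
\end{description}

Let $V_\theta$ ($\theta\in\Theta$) be the homogeneous components of $V$ as a
$Q$-module, and let $L_\theta$ be the stabilizer of $V_\theta$. Let $Z_\theta$
consist of the elements of $Q$ that act on $V_\theta$ as scalars, and put
\[
E_\theta=Q/Z_\theta.
\]
By Schur's lemma, $Z_\theta$ is the inverse image of the centre of
$Q^{V_\theta}$. So $E_\theta$ is an $\F_q$-space on which commutation defines
a non-degenerate $L_\theta$-invariant alternating form. Elements of $Q$ in
distinct cosets of $Z_\theta$ act on $V_\theta$ as linearly independent
operators, because they afford distinct characters under conjugation by $Q$.

A $p$-element that fixes every $\theta$ and centralizes every $E_\theta$
centralizes each $Q^{V_\theta}$, by coprimality, and hence centralizes $Q$.
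Consequently
\begin{equation}\label{detect}
\ell(M^Q)\leq\max_\theta\ell(M^{E_\theta})\qquad
\text{whenever }M\leq\textstyle\bigcap_\theta L_\theta.
\end{equation}

\subsection{Abelian normal subgroups of a Sylow subgroup}

Put $e_2=6$, $e_3=2$, and $e_p=1$ for $p\geq5$. Results like the next one
belong to Hall--Higman theory (see \cite{HH,Kh}), and we claim no novelty for
it. We include a proof of the form we need.

\begin{proposition}\label{abelian}
If $K$ is an abelian normal subgroup of a Sylow $p$-subgroup $P$ of $G$, then
$\dep(K,G)\leq e_p$.
\end{proposition}

\begin{proof}
Let $A$ be a $p$-chief factor of $G$; then $[A,K,K]=1$. By (L2), it suffices
to show that $\dep(K^A,G^A)\leq e_p-1$. Apply Lemma \ref{frattini} to $G^A$
and put $V=A\otimes k$. We may now suppose that (*) holds, that $K\nor P$ is
abelian and that $[V,K,K]=0$; we must show that $\dep(K^Q,L^Q)\leq e_p-1$.

The regular $k$-module of an abelian $p$-group $\prod C_{n_i}$ has Loewy
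length $1+\sum(n_i-1)$. Hence Lemma \ref{blocks} implies that the $K$-orbits
on $\Theta$ have length at most $2$. Put $L_0=\bigcap_\theta L_\theta$ and
$K_0=K\cap L_0$. If $p$ is odd then $K=K_0$.

The $K_0$-module $\mathrm{End}(V_\theta)=V_\theta^*\otimes V_\theta$ has Loewy
length at most $3$. It contains a direct sum of lines indexed by $E_\theta$
and permuted by $K_0$, so it contains $k[E_\theta]$. The abelian $q'$-group
$K_0^{E_\theta}$ has a regular orbit on $E_\theta$: take a vector with
non-zero component in each summand of a decomposition into irreducibles. It
follows that $|K_0^{E_\theta}|\leq4$. So this order is at most $p^j$, where
$j=2,1,0$ according as $p=2$, $p=3$, $p\geq5$.

A normal subgroup of order $p$ in a Sylow $p$-subgroup centralizes all
$p$-chief factors, so it has depth at most $1$ by (L2). By induction, one of
order at most $p^j$ has depth at most $j$. We apply this in each group
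$L_0^{E_\theta}$. As $M_0=\ncl_L(K_0)$ is a product of $L$-conjugates of
$\ncl_{L_0}(K_0)$, it follows from (L1) and (\ref{detect}) that
\[
\ell(M_0^Q)\leq j.
\]
This completes the proof for odd $p$.

Let $p=2$ and put $M=\ncl_L(K)$. Lemma \ref{two}, applied to $L^\Theta$, gives
$\ell(M/(M\cap L_0))\leq2$. Also $[P\cap L_0,K]\leq K_0\leq M_0$. So $K$, and
hence $M$, centralizes every $2$-chief factor of $L$ between $M_0$ and
$M\cap L_0$; thus $\ell((M\cap L_0)/M_0)\leq1$ by (L2). Altogether
$\ell(M^Q)\leq2+1+2=5$.
\end{proof}

\subsection{Permutation sections}

Put $c=\kappa_p-1$, so that $c=e_p$ for odd $p$ and $c=2e_2$ for $p=2$.

\begin{proposition}\label{down}
Assume \emph{(*)}. There is an $L$-set $X$ such that
\begin{description}
\item[(i)] for each $P$-orbit $Y\subseteq X$, the module $k[Y]$ is a section
of the $kP$-module $V$;
\item[(ii)] the kernel $M$ of $L$ on $X$ satisfies $\ell(M^Q)\leq c$.
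\end{description}
\end{proposition}

The obvious candidate $\Theta$ satisfies (i), but it may be a single point. In
that case we need a tensor decomposition, together with a well-known lemma on
colourings (cf.\ \cite{Gl}).

\begin{lemma}\label{colour}
Let $S$ be a $p$-group of permutations of $\Delta$. Put $r=3$ if $p=2$, and
$r=2$ otherwise. Then some colouring of $\Delta$ with $r$ colours has trivial
stabilizer in $S$.
\end{lemma}

\begin{proof}
Treating orbits separately, we may assume that $S$ is the $n$-fold wreath
power of $C_p$, of degree $p^n$. We claim that $S$ has at least $r$ regular
orbits on colourings. This is clear for $n=0$. Given $r$ representatives of
such orbits in degree $p^n$, colour $p$ blocks by any non-constant sequence of
them. This yields $(r^p-r)/p\geq r$ regular orbits in degree $p^{n+1}$.
\end{proof}

\begin{lemma}\label{tensor}
Assume \emph{(*)}, and let $S$ be a $p$-subgroup of $L_\theta$. There exists
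$K\nor S$ such that $k[S/K]$ is a section of the $kS$-module $V_\theta$, and
$K^{E_\theta}$ is abelian if $p$ is odd, metabelian if $p=2$.
\end{lemma}

\begin{proof}
Write $E=E_\theta$ and $U=V_\theta$. If $E=0$, take $K=S$. Otherwise choose an
orthogonal decomposition $E=\bigoplus_{\delta\in\Delta}E(\delta)$ into
non-zero subspaces permuted by $S$, with $|\Delta|$ as large as possible. Let
$K$ be the kernel of $S$ on $\Delta$.

\medskip\emph{Step 1: the structure of $K^E$.} Let $T_\delta$ be the group
induced on $E(\delta)$ by its stabilizer $S_\delta$, and let $C$ be an abelian
normal subgroup of $T_\delta$. Two homogeneous $C$-components of $E(\delta)$
are orthogonal unless their types are dual. Adding each component to the one
of dual type, we get an orthogonal decomposition of $E(\delta)$ whose terms
are permuted by $S_\delta$. This can be transported along the $S$-orbit of
$\delta$, so by maximality it has only one term. Dual modules have the same
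kernel; hence $C$ has a faithful irreducible module, and is cyclic. By
Proposition \ref{roquette}, $T_\delta$ is cyclic if $p$ is odd and metabelian
if $p=2$. As $K^E$ embeds in $\prod T_\delta$, it has the stated form.

\medskip\emph{Step 2: a filtration of $U$.} Let
$\mathcal A_\delta\subseteq\mathrm{End}(U)$ be the algebra spanned by the
inverse image of $E(\delta)$ in $Q$. It is semisimple of dimension
$|E(\delta)|$, and its centre is $k$ because $E(\delta)$ is non-degenerate. So
$\mathcal A_\delta\cong\mathrm{End}(U_\delta)$, where
$n_\delta=\dim U_\delta=|E(\delta)|^{1/2}\geq q$. These algebras commute with
each other, so
\[
U\cong\Big(\bigotimes_{\delta\in\Delta}U_\delta\Big)\otimes U_*
\]
for some non-zero space $U_*$. Moreover $S$ permutes them by conjugation.

Now $S_\delta$ acts on $\mathcal A_\delta$ through a $p$-subgroup of
$\mathrm{PGL}(U_\delta)$, and such a subgroup fixes a complete flag
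\[
U_\delta=U_\delta^0\supset U_\delta^1\supset\cdots\supset
U_\delta^{n_\delta}=0.
\]
Subspaces of $U_\delta$ correspond to left ideals of $\mathcal A_\delta$, so
we may choose one flag for each $S$-orbit and transport it by $S$. For a
function $f$ on $\Delta$ with integer values $0\leq f(\delta)<n_\delta$, put
\[
U(f)=\Big(\bigotimes_\delta U_\delta^{f(\delta)}\Big)\otimes U_*,\qquad
|f|=\sum_\delta f(\delta).
\]
Then $S$ permutes the subspaces $U(f)$ as it permutes the functions $f$. The
spaces $W_t=\sum_{|f|\geq t}U(f)$ are $S$-submodules. Using bases adapted to
the flags, we see that $W_t/W_{t+1}$ is the direct sum of the images of the
$U(f)$ with $|f|=t$, and that each image has dimension $\dim U_*$.

We have $n_\delta\geq2$, and $n_\delta\geq3$ if $p=2$. By Lemma \ref{colour},
some $f$ has stabilizer exactly $K$. Lemma \ref{blocks} now embeds $k[S/K]$ in
$W_{|f|}/W_{|f|+1}$.
\end{proof}

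\begin{proof}[Proof of Proposition \ref{down}]
Let $B_\theta$ be the largest normal subgroup of $L_\theta$ that induces a
group of $p$-length at most $c$ on $E_\theta$. Then $B_\theta^y=B_{\theta y}$
for $y\in L$. Let $X$ be the disjoint union of the coset spaces
$B_\theta\backslash L$. The kernel of $L$ on $X$ is $\bigcap B_\theta$, so
(ii) follows from (\ref{detect}).

Each $P$-orbit in $X$ has the form $Y=(P\cap B_\theta)\backslash P$. Put
$T=P\cap L_\theta$, and choose a Sylow $p$-subgroup $S$ of $L_\theta$
containing $T$. Let $K$ be given by Lemma \ref{tensor}. Proposition
\ref{abelian} shows that $K^{E_\theta}$ has depth at most $c$ in
$L_\theta^{E_\theta}$. (If $p=2$, apply it first to the derived group of
$K^{E_\theta}$, and then modulo the normal closure of that group.) Hence
$K\leq B_\theta$.

It follows that $k[S/(S\cap B_\theta)]$ is a section of the $kS$-module
$V_\theta$, and so $k[T/(T\cap B_\theta)]$ is a section of the $kT$-module
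$V_\theta$. The sum of the $P$-translates of $V_\theta$ is the module induced
from $T$ to $P$. It therefore has $k[Y]$ as a section.
\end{proof}

\section{The $p$-length}\label{plength}

Let $G$ be $p$-soluble, let $P$, $N$ and $\mathbf C$ be as in Section
\ref{perm}, and write $\kappa=\kappa_p=c+1$.

\begin{proposition}\label{key}
Let $V$ be an irreducible $\F_pG$-module having a $\mathbf C$-identity
$a\notin I^{m+1}$. Then $\ell(N^V)<\kappa m$.
\end{proposition}

\begin{proof}
If $a\notin I$ then each $a(\mathbf g)$ is a unit in the local ring $\F_pP$,
so it cannot annihilate $V$. Hence $a\in I$, and the case $m=0$ is vacuous. We
argue by induction on $m$.

We may assume that $G$ acts faithfully on $V$, so that $O_p(G)=1$, and that
$\ell(N)\geq\kappa$. Note that $\dep(P\cap N,G)=\ell(N)$. Apply Lemma
\ref{frattini} with $K=P\cap N$ to obtain $L$ and $Q$, and put $N_1=N\cap L$.
Then $P\cap N_1=P\cap N$ and $\ell(N_1^Q)\geq\ell(N)$.

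Hypothesis (*) holds for $V\otimes k$; let $X$ be given by Proposition
\ref{down}. By part (i), $a$ is a $\mathbf C$-identity of $\F_p[X]$. By part
(ii),
\[
\ell(N_1^X)\geq\ell(N)-c>0.
\]
So (L2) provides a $p$-chief factor $A$ of $L^X$, inside $N_1^X$, with
$\ell(N_1^A)\geq\ell(N)-\kappa$.

By Proposition \ref{up} and (\ref{drop}), the irreducible $\F_pL$-module $A$
has a $\mathbf C$-identity $D_j(a)\notin I^m$. The inductive hypothesis gives
$\ell(N_1^A)<\kappa(m-1)$, whence $\ell(N)<\kappa m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\mathbf C$ be the coset on which $w$ is constant, and put $m=m_p(w)$. We
may assume that $\ell(N)>0$. By (L2) there is a $p$-chief factor $V=M/M_0$ of
$G$, with $M\leq N$, such that $\ell(N^V)\geq\ell(N)-1$. This factor is covered
by $P\cap M$. Applying (\ref{fox}) in $G/M_0$, we see that each
$D_j(w)=D_j(w-1)$ is a $\mathbf C$-identity of $V$. By (\ref{drop}), one of
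these lies outside $I^m$. Hence $\ell(N^V)<\kappa(m-1)$ by Proposition
\ref{key}, and so $\ell(N)\leq\kappa(m-1)$.
\end{proof}

\section{The Fitting height}\label{fitting}

Theorem \ref{A} controls each prime separately. To control all the large
primes at once, we prove

\begin{theorem}\label{large}
For each $n$ there exists $q_0(n)$ with the following property. If a soluble
group $G$ satisfies a law of length $n$, and no prime less than $q_0(n)$
divides $|G|$, then $\h(G)<n$.
\end{theorem}

Let us first deduce the main result.

\medskip
\begin{proof}[Proof of Theorem \ref{C}]
Put $n=|w|$, and suppose first that $G$ is soluble. Let $H$ be a Hall
$p'$-subgroup. There is a normal series of $G$ with $\ell_p(G)$ factors that
are $p$-groups, and at most $\ell_p(G)+1$ further factors, each isomorphic to
a section of $H$. With Theorem \ref{A} this gives
\[
\h(G)+1\leq(\ell_p(G)+1)(\h(H)+1)\leq13n\,(\h(H)+1).
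\]
Removing the primes below $q_0(n)$ one at a time and applying Theorem
\ref{large}, we obtain $\h(G)<n(13n)^{q_0(n)}$.

In general, let $\lambda(G)$ be the least number of nonsoluble factors in a
normal series of $G$ whose factors are soluble or direct products of
non-abelian simple groups. Khukhro and Shumyatsky (\cite{KS}, Theorem 1.1)
prove that $\lambda(G)\leq2l+1$, where $l$ is the largest $2$-length of a
soluble subgroup of $G$. So Theorem \ref{A} bounds $\lambda(G)$ in terms of
$n$ (a better bound is given in \cite{FLP}). The soluble factors satisfy the
law, and can be refined as in the first paragraph.
\end{proof}

\subsection{Random lifts}

\begin{lemma}\label{dirichlet}
Given $r$ residues modulo $n\geq2$, there exists $s\not\equiv0\pmod n$ such
that each of them, multiplied by $s$, is represented by an integer of absolute
value at most $2n^{1-1/r}$.
\end{lemma}

\begin{proof}
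This is Dirichlet's box principle. Divide $[0,n)^r$ into $B^r<n$ equal cubes,
where $B=\lceil n^{1/r}\rceil-1\geq n^{1/r}/2$. Two of the $n$ multiples of
the given vector lie in the same cube.
\end{proof}

Let $Q$ be a $q$-group, $k$ an algebraically closed field of characteristic
different from $q$, and $W$ a non-trivial irreducible $kQ$-module. We call an
epimorphism $\lambda:Q\to\Z/q$ \emph{attached} to $W$ if one of the following
holds:

\begin{description}
\item[(a)] $\dim W=1$ and $y\in Q$ acts as $\zeta^{e(y)}$, where $\zeta$ is a
primitive $n$th root of unity, $e:Q\to\Z/n$ is an epimorphism, and
$\lambda\equiv e\pmod q$;
\item[(b)] $W=\bigoplus_{i\in\Z/q}W_i$, with $W_iy=W_{i+\lambda(y)}$ for all
$y\in Q$.
\end{description}

\noindent Such a $\lambda$ always exists, because a non-linear irreducible
module is induced from a maximal subgroup.

\begin{lemma}\label{lift}
Let $Q\nor G$ be a $q$-group, $V$ a $kG$-module, and $\pi:V\to W$ a
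$Q$-homomorphism, with $k$, $W$ and $\lambda$ as above. Let $v\in V$,
$\mathbf g\in G^d$, and $a=\sum_{u\in T}c_uu$, where $T\subseteq F$ has size
$t$ and each $c_u=\pm1$. Suppose that
\begin{description}
\item[(i)] $\pi(v\,u_0(\mathbf g))\neq0$ for some $u_0\in T$;
\item[(ii)] the homomorphisms $f_u=\lambda\circ\beta_u:Q^d\to\Z/q$, for
$u\in T$, are distinct.
\end{description}
Then the proportion $\rho$ of $\mathbf b\in Q^d$ with $v\,a(\mathbf{gb})=0$ is
at most $\eta_t(q)$. Here $\eta_t(q)$ depends only on $t$ and $q$, and tends
to $0$ as $q\to\infty$.
\end{lemma}

\begin{proof}
We may assume that $q>t^2$. Put $v_u=c_u\pi(v\,u(\mathbf g))$. The equation
$v\,a(\mathbf{gb})=0$ implies
\begin{equation}\label{vanish}
\sum_{u\in T}v_u\,\beta_u(\mathbf b)=0.
\end{equation}

\emph{Case (a).} We follow the usual estimate for the number of roots of a
sparse polynomial \cite{C}. Each $e_u=e\circ\beta_u$ is a homomorphism. By
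(ii) there exists $\mathbf y\in Q^d$ such that the $e_u(\mathbf y)$ are
distinct modulo $q$. Choose $s\not\equiv0$ and integers
$m_u\equiv se_u(\mathbf y)\pmod n$ with $|m_u|\leq M=2n^{1-1/t}$. The
differences of the $e_u(\mathbf y)$ are units modulo $n$, so the $m_u$ are
distinct. For fixed $\mathbf b$, the tuple $\mathbf b\mathbf y^{si}$ satisfies
(\ref{vanish}) only if $\zeta^i$ is a root of the non-zero Laurent polynomial
$\sum_uv_u\zeta^{e_u(\mathbf b)}X^{m_u}$. This happens for at most $2M$
residues $i$ modulo $n$. Averaging over $\mathbf b$ gives
$\rho\leq2M/n\leq4q^{-1/t}$.

\medskip\emph{Case (b).} Call $(\mathbf b_1,\ldots,\mathbf b_t)\in(Q^d)^t$
\emph{generic} if it satisfies no relation
\begin{equation}\label{cycle}
\sum_{i\in J}\big(f_{u_i}(\mathbf b_i)-f_{u_i'}(\mathbf b_i)\big)=0
\end{equation}
with $J$ non-empty and $u_i\neq u_i'$ in $T$. There are at most $t^{2t}$ such
relations, and by (ii) each holds with probability $1/q$.

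Fix a generic tuple, and let $\mathcal K$ be the space of all $(z_u)\in W^T$
satisfying the $t$ equations $\sum_uz_u\beta_u(\mathbf b_i)=0$. Multiplying
$\lambda$ by a unit and relabelling the $W_i$, we may suppose that
$f_u(\mathbf b_i)$ is represented by an integer $m_{ui}$ with
$|m_{ui}|\leq M=2q^{1-1/t^2}$. Let $W'$ be the sum of the $W_j$ with
$M\leq j<q-M$. We claim that $\mathcal K\cap(W')^T=0$.

Suppose that $(z_u)$ is a non-zero element of this intersection. If
$z_u\neq0$, let $n_u$ be the largest $j$ for which $z_u$ has a non-zero
component in $W_j$. The corresponding number for $z_u\beta_u(\mathbf b_i)$ is
$n_u+m_{ui}$, since all indices stay between $0$ and $q-1$. So for each $i$
the maximum of $n_u+m_{ui}$ is attained at two distinct elements $u_i,u_i'$.
These $t$ pairs are the edges of a multigraph on $t$ vertices, which must
contain a cycle. Orient the cycle and add the equations
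$m_{u_ii}-m_{u_i'i}=n_{u_i'}-n_{u_i}$ along it. The result is a relation
(\ref{cycle}), a contradiction. This proves the claim, and hence
\[
\dim\mathcal K\leq\sigma\dim W,\qquad\text{where }\sigma=t(2M+1)/q.
\]

Now choose $y\in Q$ and $\mathbf b_1,\ldots,\mathbf b_t\in Q^d$ independently
and uniformly. Conjugation by $y$ permutes the tuples $\mathbf{gb}$, so the
event
\begin{equation}\label{all}
vy\,a(\mathbf{gb}_i)=0\qquad(i=1,\ldots,t)
\end{equation}
has probability $\rho^t$. On the other hand, for a fixed generic tuple,
(\ref{all}) forces $v_{u_0}y^{u_0(\mathbf g)}$ to lie in the projection $W''$
of $\mathcal K$ to the coordinate $u_0$. This vector is uniformly distributed
in a non-zero $Q$-orbit. The proportion of such an orbit lying in $W''$ is at
most $\dim W''/\dim W\leq\sigma$: to see this, choose a basis of $W$ from the
orbit and average over its translates. Therefore
$\rho^t\leq t^{2t}/q+\sigma$.
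\end{proof}

\subsection{Large primes}

\textbf{Definition.} An \emph{$n$-sum} is an element $\sum_{u\in T}\pm u$ of
$\Z[F]$, where $1\leq|T|\leq n+1$ and $|u^{-1}u'|\leq n$ for all $u,u'\in T$.

\medskip If $a$ is an $n$-sum then so is $ua$, for each $u\in F$. Let
$a\mapsto a^*$ denote the linear extension of inversion.

\begin{lemma}\label{shorten}
Let $1\neq z\in F$ have length at most $n$. Then for some $j$, one of
$D_j(z)^*$ and $D_j(z)^*x_j^{-1}$ is an $(n-1)$-sum. We denote it by
$\widetilde z$.
\end{lemma}

\begin{proof}
Say the reduced word $z$ ends in $x_j^{\pm1}$. Both $D_j(z)$ and $x_jD_j(z)$
are signed sums of distinct terminal segments of $z$, one for each occurrence
of $x_j^{\pm1}$. The empty segment is absent from the first if $z$ ends in
$x_j^{-1}$, and from the second if $z$ ends in $x_j$. Applying $*$ gives a
signed sum of distinct non-empty initial segments of $z^{-1}$.
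\end{proof}

\begin{proposition}\label{prob}
Given $n\geq0$ and $\varepsilon>0$, there exists $q_1(n,\varepsilon)$ with the
following property. Let $G$ be a soluble group whose order has no prime
divisor less than $q_1(n,\varepsilon)$. Let $v$ be a vector in a $G$-module
$V$ over any field, and suppose that the submodule generated by $v$ has a
composition factor $Y$ with $\h(G^Y)\geq n$. Then there exists $L\leq G$ such
that, for every $n$-sum $a$, the proportion of $\mathbf g\in L^d$ with
$v\,a(\mathbf g)=0$ is at most $\varepsilon$.
\end{proposition}

\begin{proof}
For $n=0$ this holds because $v\neq0$. Let $n\geq1$, and argue by induction.

\medskip\emph{Step 1: choosing a normal subgroup.} Put $\overline G=G^Y$, and
call a chief factor or irreducible module \emph{high} if the group induced on
it has Fitting height at least $n-1$. By Gasch\"utz's theorem,
$\overline G/\mathrm F(\overline G)$ acts faithfully and completely reducibly
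on $\mathrm F(\overline G)/\Phi(\overline G)$. So there is a high chief factor
inside $O_q(\overline G)$ for some prime $q$. As $Y$ is irreducible, $q$ is
not the characteristic.

Let $G_1$ be a minimal supplement to $\mathrm C_G(Y)$ in $G$. The kernel of
$G_1\to\overline G$ lies in $\Phi(G_1)$, so $O_q(G_1)$ maps onto
$O_q(\overline G)$. Choose a normal $q$-subgroup $Q$ of $G_1$, minimal subject
to $Q^Y$ containing a high chief factor of $\overline G$. If $Q_0$ is maximal
among the normal subgroups of $G_1$ properly contained in $Q$, then $Q_0^Y$
contains no such factor, and so $Q/Q_0\cong Q^Y/Q_0^Y$ is high. Dually, every
irreducible submodule of the $\F_qG_1$-module $\mathrm{Hom}(Q,\Z/q)$ is high.

Since $Q$ acts non-trivially on $Y$, it moves some $G$-translate of $v$.
Replacing $G_1$ and $Q$ by conjugates, we may assume that $Q$ moves $v$.
Extend scalars to an algebraically closed field. By Maschke's theorem there is
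a $Q$-homomorphism $\pi_0$ from $V$ to a non-trivial irreducible module $W_0$
with $\pi_0(v)\neq0$. Let $\lambda_0\in\mathrm{Hom}(Q,\Z/q)$ be attached to
$W_0$. Apply the inductive hypothesis to $G_1$ and the vector $\lambda_0$,
with parameters $n-1$ and $\varepsilon'=\varepsilon/(2(n+1)^2)$. This gives a
subgroup $L_1\leq G_1$, and we put $L=L_1Q$.

\medskip\emph{Step 2: counting.} Let $a$ be an $n$-sum with support $T$, and
fix $u_0\in T$. Given $\mathbf g\in L_1^d$, put $s=u_0(\mathbf g)$. Let $W$ be
the space $W_0$ with $y\in Q$ acting as $sys^{-1}$, and define
$\pi(v')=\pi_0(v's^{-1})$. Then $\pi:V\to W$ is a $Q$-homomorphism satisfying
condition (i) of Lemma \ref{lift}, and $\lambda=\lambda_0s$ is attached to
$W$.

Suppose that condition (ii) fails. Then $f_u=f_{uz}$ for some $u,uz\in T$ with
$1\leq|z|\leq n$. For $y\in Q$, the conjugate tuple $\mathbf g^y$ has the form
$\mathbf{gb}$, with $\beta_u(\mathbf b)=[u(\mathbf g),y]$. Hence
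$\lambda(y^{u(\mathbf g)})=\lambda(y^{u(\mathbf g)z(\mathbf g)})$ for all $y$;
that is, $z(\mathbf g)$ fixes $\lambda$. Since
$\beta_{uz}=\beta_u^{z(\mathbf g)}\beta_z$, it follows that
$\lambda\circ\beta_z=0$. By (\ref{fox}) this says that
$\lambda\cdot D_j(z)^*(\mathbf g)=0$ for every $j$. Therefore
\[
\lambda_0\cdot(u_0\widetilde z)(\mathbf g)=0.
\]
Here $u_0\widetilde z$ is one of fewer than $(n+1)^2$ fixed $(n-1)$-sums. So
condition (ii) fails for a proportion at most $\varepsilon/2$ of the tuples
$\mathbf g\in L_1^d$.

If $\mathbf g\in L_1^d$ and $\mathbf b\in Q^d$ are uniform and independent,
then $\mathbf{gb}$ is uniform in $L^d$. By Lemma \ref{lift}, the probability
that $v\,a(\mathbf{gb})=0$ is at most
$\varepsilon/2+\max_{t\leq n+1}\eta_t(q)$. This is at most $\varepsilon$ if we
take $q_1(n,\varepsilon)\geq q_1(n-1,\varepsilon')$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
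Take $q_0(n)=q_1(n-1,\frac12)$. Let $w$ be the law and $A$ a chief factor of
$G$. By (\ref{fox}), each $D_j(w)(\mathbf g)$ annihilates $A$. So
$\widetilde w(\mathbf g)$ annihilates the dual module for every
$\mathbf g\in G^d$. As $\widetilde w$ is an $(n-1)$-sum, Proposition
\ref{prob} shows that $\h(G^A)<n-1$. The Fitting subgroup is the intersection
of the centralizers of the chief factors, so $\h(G)<n$.
\end{proof}

\section{Applications}

\subsection{Profinite groups}

\begin{proof}[Proof of Corollary \ref{prof}]
Put $G_0=G$. Let $G_{2i+1}$ be the pronilpotent residual of $G_{2i}$, and let
$G_{2i+2}$ be the intersection of the open normal subgroups of $G_{2i+1}$ with
non-abelian simple quotient (or $G_{2i+1}$ if there are none). The factors of
this series have the required form, and its terms map onto the corresponding
terms for each finite continuous quotient of $G$. In a finite group, the term
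with index $2i$ lies in the $i$th term of any descending series of the kind
given by Theorem \ref{C}. Hence $G_{2f(|w|)}=1$, where $w$ is the law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
It suffices to show that, for each $w\neq1$, the closed set of solutions of
$w=1$ in $P^d$ has empty interior. Otherwise it contains a coset of
$(P\cap N)^d$ for some open normal subgroup $N$ of $G$. By Theorem \ref{B},
every finite continuous quotient of $G$ then has $p$-length at most
$\ell_p(G/N)+13|w|$, contrary to hypothesis.
\end{proof}

\subsection{Residually finite groups}

\begin{proof}[Proof of Corollary \ref{prop}]
The profinite completion of the given group is infinite and satisfies the law.
Consider the first infinite factor in the series of Corollary \ref{prof}. It
is a quotient of $\widehat H$ for some subgroup $H$ of finite index, and $H$
is finitely generated. Only finitely many non-abelian finite simple groups
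satisfy a given law \cite{J}, and $H$ has only finitely many homomorphisms to
each of them. So this factor is pronilpotent. If $H/H'$ is infinite, then
every pro-$p$ completion of $H$ is infinite. If not, the factor has only
finitely many non-trivial Sylow subgroups, and one of them is infinite.
\end{proof}

Recall the derived words: $\delta_0=x_1$, and
$\delta_{i+1}=[\delta_i,\delta_i]$ on disjoint sets of variables. Every
$\delta_{i+1}$-value is a $\delta_i$-value. We quote two results about a
multilinear commutator $v$:

\begin{description}
\item[(C)] Theorem \ref{D} holds when $n$ is a prime power \cite{S2}.
\item[(D)] If $G$ is soluble, then $v(G)$ has a finite normal series whose
factors are abelian and generated by images of $v$-values (\cite{FM},
Theorem B).
\end{description}

\begin{proof}[Proof of Theorem \ref{D}]
Choose $r\geq1$ such that every $\delta_r$-value is a $v$-value. Then $G$
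satisfies $\delta_r^n=1$. By (D), the group $v(G)/G^{(r)}$ is locally finite.
So it suffices to show that a subgroup $K$ generated by finitely many
$\delta_r$-values of $G$ is finite.

The set of $\delta_r$-values of $G$ is closed under conjugation and under
taking commutators. Hence each derived subgroup $K^{(i)}$ is generated by
elements of finite order. It follows by induction that
\begin{equation}\label{derived}
K/K^{(i)}\text{ is finite for every }i.
\end{equation}

We claim that every subgroup of finite index in $K$ has finite
abelianization. If not, $K$ has a quotient $\overline K$ with a free abelian
normal subgroup $A\neq1$ of finite index. A value of $\delta_r$ whose first
argument is in $A$ lies in $A$ and has finite order, so it is trivial. Thus
$[a,y_0,\ldots,y_{r-1}]=1$ whenever $a\in A$ and each $y_i$ is a
$\delta_i$-value in $\overline K$. In particular, each $\delta_r$-value acts
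unipotently on $A$; having finite order, it acts trivially. So
$\overline K^{(r)}$ is central-by-finite, and $\overline K^{(r+1)}$ is finite
by Schur's theorem. With (\ref{derived}), this makes $\overline K$ finite, a
contradiction.

Suppose that $K$ is infinite. By Corollary \ref{prop}, some subgroup of finite
index has an infinite residually-$p$ quotient $H$. This group satisfies
$\delta_r^{n_p}=1$, where $n_p$ is the $p$-part of $n$, so $H^{(r)}$ is
locally finite by (C). The claim shows that $H^{(r)}$ has finite index in $H$.
It is therefore finitely generated, and hence finite. So $H$ is finite, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exp}]
By \cite{NS}, Theorem 1.2, there exists $t=t(d)$ such that every element in
the derived group of a finite $d$-generator group is a product of $t$
commutators. Suppose that $G_1,G_2,\ldots$ satisfy the hypotheses and that
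elements $g_i\in G_i'$ have unbounded orders. Then $(g_i)$ is a product of $t$
commutators in the residually finite group $\prod G_i$, and it has infinite
order. This contradicts Theorem \ref{D}.
\end{proof}

\begin{thebibliography}{FLP}

\bibitem[Ab]{Ab} M. Ab\'ert, Group laws and free subgroups in topological
groups, \emph{Bull. London Math. Soc.} \textbf{37} (2005), 525--534.

\bibitem[B1]{B1} E. G. Bryukhanova, The $2$-length and $2$-period of a finite
solvable group, \emph{Algebra and Logic} \textbf{18} (1979), 5--20.

\bibitem[B2]{B2} E. G. Bryukhanova, Connection between the $2$-length and the
derived length of a Sylow $2$-subgroup of a finite solvable group,
\emph{Math. Notes} \textbf{29} (1981), 85--90.

\bibitem[C]{C} R. Canetti, J. Friedlander, S. Konyagin, M. Larsen, D. Lieman
and I. Shparlinski, On the statistical properties of Diffie--Hellman
distributions, \emph{Israel J. Math.} \textbf{120} (2000), 23--46.

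\bibitem[FLP]{FLP} F. Fumagalli, F. Leinen and O. Puglisi, An upper bound for
the nonsolvable length of a finite group in terms of its shortest law,
\emph{Proc. London Math. Soc.} \textbf{125} (2022), 1066--1082.

\bibitem[FM]{FM} G. A. Fern\'andez-Alcober and M. Morigi, Outer commutator
words are uniformly concise, \emph{J. London Math. Soc.} \textbf{82} (2010),
581--595.

\bibitem[Fo]{Fo} R. H. Fox, Free differential calculus, I, \emph{Annals of
Math.} \textbf{57} (1953), 547--560.

\bibitem[Gl]{Gl} D. Gluck, Trivial set-stabilizers in finite permutation
groups, \emph{Canad. J. Math.} \textbf{35} (1983), 59--67.

\bibitem[Go]{Go} D. Gorenstein, \emph{Finite groups}, 2nd ed., Chelsea, New
York, 1980.

\bibitem[HH]{HH} P. Hall and G. Higman, On the $p$-length of $p$-soluble
groups and reduction theorems for Burnside's problem, \emph{Proc. London Math.
Soc.} (3) \textbf{6} (1956), 1--42.

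\bibitem[Hu]{Hu} B. Huppert, \emph{Endliche Gruppen I}, Springer-Verlag,
Berlin, 1967.

\bibitem[J]{J} G. A. Jones, Varieties and simple groups, \emph{J. Austral.
Math. Soc.} \textbf{17} (1974), 163--173.

\bibitem[Kh]{Kh} E. I. Khukhro, Problems of bounding the $p$-length and
Fitting height of finite soluble groups, \emph{J. Sib. Fed. Univ. Math. Phys.}
\textbf{6} (2013), 462--478.

\bibitem[KN]{KN} E. I. Khukhro and V. D. Mazurov (eds.), \emph{Unsolved
problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem[KS]{KS} E. I. Khukhro and P. Shumyatsky, Nonsoluble and
non-$p$-soluble length of finite groups, \emph{Israel J. Math.} \textbf{207}
(2015), 507--525.

\bibitem[M]{M} J. McLaughlin, Some subgroups of $\mathrm{SL}_n(\F_2)$,
\emph{Illinois J. Math.} \textbf{13} (1969), 108--115.

\bibitem[NS]{NS} N. Nikolov and D. Segal, Generators and commutators in finite
groups; abstract quotients of compact groups, \emph{Invent. Math.}
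\textbf{190} (2012), 513--602.

\bibitem[S1]{S1} P. Shumyatsky, On groups with commutators of bounded order,
\emph{Proc. Amer. Math. Soc.} \textbf{127} (1999), 2583--2586.

\bibitem[S2]{S2} P. Shumyatsky, Verbal subgroups in residually finite groups,
\emph{Quart. J. Math.} \textbf{51} (2000), 523--528.

\bibitem[S3]{S3} P. Shumyatsky, Commutators in residually finite groups,
\emph{Israel J. Math.} \textbf{182} (2011), 149--156.

\bibitem[W]{W} J. S. Wilson, On the structure of compact torsion groups,
\emph{Monatsh. Math.} \textbf{96} (1983), 57--66.

\end{thebibliography}
\end{document}
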